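\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\q}{\operatorname{q}}
\newcommand{\dee}{\operatorname{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Tor}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\z}{\zeta}
\newcommand{\De}{\Delta}

\begin{document}

\title[Microscopic displacement of arbitrary gaps]{Microscopic displacement and Coulomb's law for arbitrary gaps in dimer systems on the hexagonal lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciucu proved, for a special family of holes of even charge in lozenge tilings of the plane, that the relative change in correlation under a microscopic displacement of one hole is given by the electric field of the others. We prove this for arbitrary holes. The error term has optimal order and is uniform in the positions of the holes that stay fixed. We deduce Ciucu's 2008 conjecture that the correlation of arbitrary holes obeys Coulomb's law, including the conjectured form of the multiplicative constant. For triangular holes of any side-lengths we evaluate this constant in terms of the Barnes $G$-function.
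\end{abstract}

\maketitle

\section{Introduction}

Remove finitely many unit triangles from the triangular lattice, group them into holes, and tile the rest of the plane by lozenges. The correlation of the holes is a normalized count of these tilings. It can be studied on two scales:

\medskip
(1) How does the correlation depend on the positions of the holes when they are far apart?

\smallskip
(2) By what factor does it change when one hole moves by a fixed lattice vector?

\medskip
Ciucu conjectured in \cite{ov} that for all holes the answer to (1) is given by Coulomb's law of two dimensional electrostatics. He proved this for symmetric arrangements of triangles of side two together with one unit triangle in \cite{sc}, and for triangles of even sides and certain collinear unions of triangles of side two in \cite{ec}. An extension of the latter work to periodic graphs is in \cite{gsp}. Ciucu and Fischer \cite{CF} treated a symmetric arrangement with three odd triangles, assuming a conjectured product formula.

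On the square lattice the question goes back to Fisher and Stephenson \cite{FS} and Hartwig \cite{Har}. It was answered there for unit holes by Dub\'edat \cite{Dub}, and for holes along a diagonal by Ciucu \cite{gd}. Dub\'edat works with superpositions of an isoradial graph and its dual, a class that does not contain the hexagonal lattice.

Question (2) is finer, as the effect is no larger than the error in Coulomb's law. It was answered in \cite[Theorem 2.1]{micro} under three assumptions: each hole is a collinear union of equally oriented triangles of side two, the slopes of these unions satisfy a congruence modulo 3, and all mutual distances have the same order of magnitude.

In this paper we remove all three assumptions (Theorem \ref{main}). Our error term is summable, so the answer to (2) also answers (1), and this proves the conjecture of \cite{ov} (Theorem \ref{coulomb}). For triangular holes we obtain the constants predicted in \cite{CF} (Theorem \ref{const}).

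The proofs in \cite{ec,micro} rest on determinants of bounded size, which are not available when distant holes have odd charge. We study instead the inverse Kasteleyn matrix in the presence of triangular holes of arbitrary sides, and treat every other hole as a finite rank perturbation of a triangle. The plan of controlling single steps by multivalued discrete holomorphic functions, and then summing over the steps, is that of Dub\'edat \cite{Dub}; see also Chelkak, Hongler and Izyurov \cite{CHI} for the Ising model. What makes it work here is a Liouville theorem for the complement of a triangle, and an a priori estimate that is uniform in the positions of the holes.

\section{Definitions and statement of results}

Draw the triangular lattice with edges of unit length and with one family of lines vertical. A {\it monomer} is a unit triangle, and a {\it hole} is any finite set of monomers, connected or not. The {\it charge} $\q(O)$ counts the right-pointing monomers of $O$ with weight $1$ and the left-pointing ones with weight $-1$. We call $O$ {\it admissible} if its complement in the plane has a lozenge tiling. The right- and left-pointing triangular holes of side $k$ are denoted by $\triangleright_k$ and $\triangleleft_k$.

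We use the correlation of \cite{ov} (it is called $\widetilde\omega$ in \cite[Section 3]{CF}). Let $H$ be the union of the disjoint holes $O_1,\dots,O_n$, and write $\omega(O_1,\dots,O_n)=\omega(H)$. Let $\Tor_N$ be the torus made from a lattice rhombus of side $N$ centered at the origin, and let $\M$ denote the number of tilings. Then
\begin{align}
\omega(H)&:=\lim_{N\to\infty}\frac{\M(\Tor_N\setminus H)}{\M(\Tor_N)}&&\text{if }\q(H)=0,\label{def0}\\
\omega(H)&:=\lim_{r\to\infty}\frac{r^{\q(H)/2}}{\sqrt{C_0}}\,\omega(H,\triangleleft_1(r))&&\text{if }\q(H)>0.\label{def1}
\end{align}
Here $\triangleleft_1(r)$ lies $r$ steps from the origin in a fixed lattice direction, and $C_0$ is defined by $\omega(\triangleright_1,\triangleleft_1(r))\sim C_0r^{-1/2}$. Negative charges are handled by reflection in a vertical lattice line. The existence of all these limits is part of our results.

The shapes of the holes are fixed throughout, and their positions vary by lattice translations. Attach a marked point to each shape, let $\mathbf x_i$ be the marked point of $O_i$, and set
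\[
\dee_{ij}=|\mathbf x_i-\mathbf x_j|,\qquad R_i=\min_{j\ne i}\dee_{ij},\qquad R=\min_iR_i .
\]
For a lattice vector $\la$ define, following \cite{micro},
\[
T_\la=\frac{\omega(O_1+\la,O_2,\dots,O_n)}{\omega(O_1,O_2,\dots,O_n)}-1,
\qquad
\mathbf T=\frac12\sum_{j=2}^n\q(O_j)\frac{\mathbf x_1-\mathbf x_j}{\dee_{1j}^2}.
\]
The implied constants in our theorems depend only on the marked shapes and on $\la$.

\begin{theo}\label{main}
Let $O_1,\dots,O_n$ have arbitrary shapes. Then, uniformly over all placements with $\omega(O_1,\dots,O_n)\neq0$,
\begin{equation}\label{emain}
T_\la=\q(O_1)\,\mathbf T\cdot\la+O(R_1^{-2}),\qquad R_1\to\infty .
\end{equation}
\end{theo}

\begin{theo}\label{coulomb}
The limits \eqref{def0} and \eqref{def1} exist, and $\omega(O)>0$ if and only if $O$ is admissible. For arbitrary shapes, uniformly over all placements,
\begin{equation}\label{ecoulomb}
\omega(O_1,\dots,O_n)=\bigl(1+O(R^{-1})\bigr)\prod_{i=1}^n\omega(O_i)\prod_{i<j}\dee_{ij}^{\,\q(O_i)\q(O_j)/2},\qquad R\to\infty .
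\end{equation}
\end{theo}

\begin{theo}\label{const}
Let $G$ be the Barnes function. For every $k\ge1$,
\[
\omega(\triangleright_k)=\omega(\triangleleft_k)=\frac{3^{k^2/8}}{(2\pi)^{k/2}}\,G\Bigl(\frac k2+1\Bigr)^2 .
\]
In particular, two opposite monomers at distance $r$, in any direction, have correlation asymptotic to $C_0r^{-1/2}$, where $C_0=3^{1/4}G(3/2)^4/(2\pi)=0.2737\ldots$.
\end{theo}

\begin{rem}
The correlation used in \cite{micro} neutralizes $H$ by triangles of side two. By \eqref{ecoulomb} it equals $\omega(\triangleleft_2)^{|\q(H)|/2}\omega(H)$, so it gives the same $T_\la$. Thus \cite[Theorem 2.1]{micro} is a special case of Theorem \ref{main}. The error there is $o(1/R)$ in general, and $O(R^{-2})$ along exact dilations of a fixed configuration.
\end{rem}

\begin{rem}
Both error terms have the best possible order. Take two lozenges whose short diagonals lie on the same vertical line, at a distance $r$ divisible by 3. By \eqref{line} below, moving them one step further apart gives $T_\la=-27/(4\pi^2(r+1)^2)$, while the main term of \eqref{emain} is zero. For \eqref{ecoulomb}, take a lozenge and a monomer and use Theorem \ref{field}.
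\end{rem}

\section{Reducing to finite determinants}

We label the right-pointing ({\it black}) monomers by the $v=(v_0,v_1,v_2)\in\Z^3$ with coordinate sum $-1$, and the left-pointing ({\it white}) ones by those with sum $-2$. They are the vertices of the hexagonal lattice, in which a white vertex $w$ has neighbors $w+e_0$, $w+e_1$, $w+e_2$. With $\z=e^{2\pi i/3}$, put
\[
z(v)=v_0+v_1\z+v_2\z^2,\qquad \chi(v)=\z^{v_1+2v_2}.
\]
The point $z(v)$ is the center of the monomer $v$, after all lengths are multiplied by $\sqrt3$. We view functions of $z$ as functions on the vertices.

Let $Kf(w)=\sum_jf(w+e_j)$. The coupling function $P(b,w)$ is the mean of $s^{b_1-w_1}t^{b_2-w_2}/(1+s+t)$ over $|s|=|t|=1$. We recall from \cite{Ke,KOS} that it is a two-sided inverse of $K$, that it equals $1/3$ on edges, and that
\begin{equation}\label{Pas}
P(b,w)=\frac{\sqrt3}{\pi}\re\frac{\chi(b-w)}{z(b-w)}+O\bigl(|z(b-w)|^{-2}\bigr).
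\end{equation}

Given a finite set $H$ of vertices, join them in pairs by curves, called {\it cuts}, which avoid the other vertices and cross edges transversally. If $|H|$ is odd, one cut runs to infinity. Let $K_H$ be obtained from $K$ by deleting the rows and columns in $H$, and changing the sign of an edge each time a cut crosses it. Another choice of cuts only multiplies some rows and columns by $-1$. Equivalently, $K_H$ is the operator $K$ acting on two-valued functions that change sign around each vertex of $H$.

If $\q(H)=0$, we can adjoin an identity block on $H$ and write $K_H\oplus I=K+U$, where $U$ has finitely many non-zero entries. Then $\det(I+UP)$ is a finite determinant.

\begin{prop}\label{det}
Let $\q(H)=0$.

\textup{(a)} The limit \eqref{def0} exists and equals $|\det(I+UP)|$.

\textup{(b)} Suppose that $K_Hf=0$ has no non-zero solution with $f=O(1/|z|)$. Then $\omega(H)>0$, and $K_H$ has a two-sided inverse $P_H$ whose rows and columns are $O(1/|z|)$. Let $H'$ be neutral, and suppose that $K_{H'}=K_H+V$ after adjoining identity blocks and relabeling finitely many rows and columns. Then, with the corresponding block adjoined to $P_H$,
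\begin{equation}\label{ratio}
\omega(H')/\omega(H)=|\det(I+VP_H)| .
\end{equation}
If $H'$ is obtained by adding disjoint lozenges $w_ib_i$ to $H$, this ratio equals $|\det (P_H(b_i,w_j))|$.
\end{prop}

\begin{proof}
We use Kasteleyn's formula with four determinants (cf.\ \cite{CR}), and must check that its signs do not depend on $H$. Let $\gamma$ be the union of the cuts. For a perfect matching $m$ of $\Tor_N\setminus H$, the sum of $m$, $\gamma$ and all edges of the hexagonal lattice on $\Tor_N$ is a cycle modulo 2. Let $[m]$ be its homology class modulo 2. Rotating $m$ along an alternating cycle $C$ adds $[C]$ to $[m]$, and multiplies its term in the determinant by $(-1)^{|C|/2+1+C\cdot\gamma}$.

If $C$ is contractible, Euler's formula shows that $|C|/2+1$ has the parity of the number of enclosed vertices. Those not in $H$ are matched among themselves, so this is the parity of $C\cdot\gamma$, and the sign is unchanged.

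If $C$ is not contractible, then $[C]\ne0$, and $C$ turns left as often as right. So $|C|/2$ edge-ends leave it to the right, none of them in $m$. Pushing $C$ slightly to the right gives $[m]\cdot[C]\equiv|C|/2+C\cdot\gamma$. Hence the sign changes exactly when $[m]\cdot[C]=0$, that is, when one of $[m]$ and $[m]+[C]$ is zero.

Thus the matchings with $[m]=0$ have one sign, and all others have the opposite sign. The class $[m]$ is determined by $N$ and the parities of the numbers of dimers that cross the two sides of the rhombus. For $\theta\in\{\pm1\}^2$ let $K^\theta$ be the matrix $K$ on $\Tor_N$, with the edges crossing these sides weighted by $\theta_1$ and $\theta_2$. We obtain
\[
\M(\Tor_N\setminus H)=\Bigl|\sum_\theta a_\theta\det(K^\theta+U)\Bigr|,
\]
with $a_\theta=\pm\frac12$ independent of $H$. So (a) follows once we show that
\begin{equation}\label{each}
\det(K^\theta+U)=\det(I+UP)\det K^\theta+o(\M(\Tor_N)).
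\end{equation}

The eigenvalues of $K^\theta$ are $1+s+t$, with $s^N=\theta_1$ and $t^N=\theta_2$. Unless $3\mid N$ and $\theta=(1,1)$, these points $(s,t)$ stay at distance at least $c/N$ from the two zeros of $1+s+t$. The entries of $(K^\theta)^{-1}$ are then Riemann sums converging to those of $P$. As $|\det K^\theta|\le\M(\Tor_N)$, this gives \eqref{each}.

In the exceptional case let $\Pi$ be the orthogonal projection on the two-dimensional kernel, and let $D'$ be the product of the non-zero eigenvalues. The entries of $\Pi$ are $O(N^{-2})$, so $(K^\theta+\tau\Pi/N)^{-1}\to P$ entrywise, uniformly for $|\tau|=1$. Therefore
\[
\det(K^\theta+\tau\Pi/N+U)=\tau^2N^{-2}D'\bigl(\det(I+UP)+o(1)\bigr).
\]
Averaging over $\tau$ gives $\det(K^\theta+U)=o(N^{-2}|D'|)$. Now compare $|D'|$ with $|\det K^{(1,-1)}|$, using $\prod_t|1+s+t|=|(-1-s)^N-\theta_2|$. For $s=\z^{\pm1}$ the ratio of the corresponding factors is $N/2$. For $s$ at $k\ge1$ steps from the nearer of these points it is at most $(1+e^{-ck})/(1-e^{-ck})$. Hence $D'=O(N^2\M(\Tor_N))$, and \eqref{each} holds in this case too.

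For (b), if $\det(I+UP)=0$, there is a finitely supported $h\ne0$ with $(K+U)Ph=0$. This contradicts the hypothesis. So the matrix $P-PU(I+PU)^{-1}P$ is defined. It inverts $K+U$, and we let $P_H$ be its restriction to the complement of $H$. For $\theta=(-1,-1)$ the same formula shows that the inverse of $K_H$ on the torus converges to $P_H$. The two formulas for $\omega(H')/\omega(H)$ are then limits of the corresponding identities for finite matrices, the second being Jacobi's identity for minors.
\end{proof}

\section{A product formula for two collinear triangles}

Let $w_y=(0,y,-2-y)$ and $b_y=w_y+e_0$. The edges $w_yb_y$ cross one vertical lattice line, and (see \cite{Ke})
\begin{equation}\label{line}
P(b_x,w_y)=\frac1{2\pi}\int_{2\pi/3}^{4\pi/3}e^{i(y-x)\theta}\,d\theta .
\end{equation}
Because of forced lozenges, removing $b_1,\dots,b_k$ and $w_{r+1},\dots,w_{r+k}$ amounts to removing a $\triangleright_k$ and a $\triangleleft_k$. Let $\omega_k(r)$ be their correlation.

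\begin{prop}\label{pair}
As $r\to\infty$, we have $\omega_k(r)\sim 3^{k^2/4}(2\pi)^{-k}\,G(\frac k2+1)^4\,r^{-k^2/2}$.
\end{prop}

\begin{proof}
Two consecutive monomers in a string can be joined by a cut that crosses no edge. So for $k=2s$ we have $\omega_k(r)=|\det(P(b_x,w_{r+y}))_{x,y=1}^k|$. By Andr\'eief's identity,
\[
\omega_k(r)=\frac1{k!(2\pi)^k}\Bigl|\int\prod_{a<b}(t_a-t_b)(t_a^{-1}-t_b^{-1})\prod_at_a^{r-1}dt_a\Bigr|,
\]
where each $t_a$ may be taken along $[\z,0]\cup[0,\bar\z]$. Substitute $t_a=\z^{\pm1}e^{-x_a/r}$. The terms with $j$ variables on the first segment are $O(r^{-j^2-(k-j)^2})$, so $j=s$ dominates. Thus
\[
\omega_k(r)\sim\frac{3^{s^2}r^{-2s^2}}{s!^2(2\pi)^k}\Bigl(\int_{\mathbb R_+^s}\prod_{a<b}(x_a-x_b)^2\prod_ae^{-x_a}dx_a\Bigr)^2 .
\]
This Laguerre integral equals $s!\,G(s+1)^2$, which proves the even case.

For odd $k$, one more cut joins $b_k$ to $w_{r+1}$, crossing the edges $w_yb_y$ with $k<y\le r$. Border $K$ by the rows $\delta_{b_x}$ $(1\le x\le r)$ and the columns $\delta_{w_y}$ $(k<y\le r+k)$, with $\frac12\delta_{xy}$ in the corner. Eliminating the $r-k$ entries $\frac12$ produces the signs of the cut, and the remaining border deletes the monomers. Eliminating $K$ instead, we find
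\[
\omega_k(r)=2^{-k}\bigl|\det\bigl(\delta_{xy}-2P(b_x,w_y)\bigr)_{1\le x\le r,\ k<y\le r+k}\bigr| .
\]
This is the Toeplitz determinant $D_r$ whose symbol is $-t^k$ on the arc in \eqref{line} and $t^k$ elsewhere.

Ehrhardt's theorem \cite{Ehr} (see \cite[Theorem 1.1]{DIK}) contains the following statement. Let $\beta\in\mathbb R\setminus\Z$. For $j=1,2$ let $g_j(t)$ equal $e^{i\pi\beta}$ if $0\le\arg t<2\pi j/3$, and $e^{-i\pi\beta}$ if $2\pi j/3\le\arg t<2\pi$. Then the symbol $t^{2\beta}g_1g_2$ satisfies
\[
|D_r|\sim r^{-2\beta^2}|\z-\bar\z|^{2\beta^2}G(1+\beta)^2G(1-\beta)^2 .
\]
Up to sign, our symbol is the case $\beta=k/2$. Finally, $G(x+1)=\Gamma(x)G(x)$ and the reflection formula for $\Gamma$ give $|G(1-\frac k2)|=\pi^{-k/2}G(1+\frac k2)$.
\end{proof}

\section{Proof of Theorem \ref{main} for neutral, well separated holes}

For $p\in\Z^3$ let $\De_p$ consist of the vertices $v$ for which the three inequalities $v_j\ge p_j$ are all true or all false. It is a triangular hole with center $z(p)$, charge $q=-p_0-p_1-p_2$ and side $|q|$. We allow $q=0$, in which case the triangle is empty but still has a center. For triangles $\De_1,\dots,\De_n$ with charges $q_i$ and centers $z_i$, which serve as their marked points, set
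\[
A_i=\frac12\sum_{j\ne i}\frac{q_j}{z_i-z_j},\qquad \phi(z)=\prod_i(1+|z-z_i|)^{q_i/2}.
\]
When $\la$ is written in the coordinate $z$, the product $\mathbf T\cdot\la$ becomes $\re(\la A_1)$. Moving the marked points by bounded amounts changes $A_1$ by $O(R_1^{-2})$.

The analytic part of the proof is the following result, which is proved in Section \ref{analysis}. Near each triangle we keep the cuts in a fixed position relative to it.

\begin{prop}\label{green}
For each triangle $\De$ there are a real kernel $P_\De(b,w)$ and a complex kernel $Q_\De(b,w)$, which move with $\De$ under translations, with the following properties. Let $H=\De_1\cup\dots\cup\De_n$ be neutral, with fixed charges and $R$ large.

\textup{(a)} The hypothesis of Proposition \textup{\ref{det}(b)} holds.

\textup{(b)} If $b$ and $w$ are at bounded distance from $z_i$, then
\[
P_H(b,w)=P_{\De_i}(b,w)+\re\bigl(A_iQ_{\De_i}(b,w)\bigr)+O(R_i^{-2}).
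\]
For an empty triangle, $P_\De=P$ and $Q_\De(b,w)=\frac{\sqrt3}\pi\chi(b-w)$.

\textup{(c)} If $b$ is at bounded distance from $z_i$, and $w$ from $z_j$, with $i\neq j$, then
\[
P_H(b,w)=\frac{\phi(z_i)}{\phi(z_j)}\,O\Bigl(\frac1{\max(R_i,R_j)}\Bigr).
\]

\textup{(d)} If the distances of $b$ and $w$ from $\De$ are both comparable to $r$, then $|P_\De(b,w)|=|P(b,w)|+O(1/r)$.
\end{prop}

Attach to each hole $O_i$ a triangle $\De_i$ of the same charge, which moves along with it.

\begin{prop}\label{replace}
To each such pair $(O,\De)$ one can assign numbers $\rho\ge0$ and $\mu\in\C$, with $\rho=1$ if $O=\De$, so that the following holds. If the total charge is zero, $\rho_2,\dots,\rho_n>0$ and $R$ is large, then $\omega(\De_1,O_2,\dots,O_n)>0$ and
\begin{equation}\label{erep}
\frac{\omega(O_1,O_2,\dots,O_n)}{\omega(\De_1,O_2,\dots,O_n)}=|\rho_1+\re(\mu_1A_1)|+O(R_1^{-2}).
\end{equation}
\end{prop}

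\begin{proof}
Let $H=\bigcup\De_i$ and $H'=\bigcup O_i$. We get cuts for $H'$ from those for $H$ by adding, for each $i$, fixed cuts that pair up the symmetric difference of $O_i$ and $\De_i$. Since $\q(O_i)=\q(\De_i)$, the adjoining and relabeling in Proposition \ref{det}(b) can be done separately near each hole. Thus $V=\bigoplus V_i$, where $V_i$ is a fixed finite matrix located near $z_i$.

View $I+VP_H$ as an $n\times n$ block matrix, and multiply block $(i,j)$ by $\phi(z_j)/\phi(z_i)$. This preserves the determinant. By Proposition \ref{green}, the off-diagonal blocks are now $O(1/\max(R_i,R_j))$. The diagonal blocks are $B_i+\re(A_iB_i')+O(R_i^{-2})$, with fixed matrices $B_i$ and $B_i'$. Put $\rho_i=|\det B_i|$.

Deleting the first block row and column leaves the matrix that computes $\omega(\De_1,O_2,\dots,O_n)/\omega(H)$. For large $R$ it has a bounded inverse. So the left side of \eqref{erep} is the absolute value of the determinant of a Schur complement, and this complement is $B_1+\re(A_1B_1')+O(R_1^{-2})$. Expanding its determinant to first order in $A_1$ gives \eqref{erep}.
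\end{proof}

If $O$ is not admissible, then by K\"onig's lemma there is a disc whose monomers outside $O$ cannot be covered by disjoint lozenges avoiding $O$. So no tilings exist when $O$ is far from the other holes. By Proposition \ref{green}(a), triangles are therefore admissible.

\begin{lem}\label{pos}
If $O$ is admissible, then $\rho>0$.
\end{lem}

\begin{proof}
Let $\De'$ be a triangle of charge $-\q(O)$. Let $N\to\infty$, and then send $\De'$ to infinity. By Propositions \ref{det} and \ref{green}, the uniform measure on the tilings of $\Tor_N\setminus(\De\cup\De')$ converges weakly to a measure $\mathbb P$ on the tilings of the complement of $\De$. Under $\mathbb P$, disjoint edges $w_ib_i$ are all present with probability $|\det(P_\De(b_i,w_j))|$.

It suffices to find a finite region $D\supset O\cup\De$ such that $D\setminus O$ has a tiling, and the event $E_D$ that no lozenge crosses $\partial D$ has positive probability. Indeed, retiling $D$ then gives $\rho\ge\mathbb P(E_D)/\M(D\setminus\De)$.

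We use height functions \cite{Th}. Let $\|\cdot\|$ be the graph distance from the origin on the triangular lattice, and let $\Omega_r$ be the lattice hexagon $\|\cdot\|\le r$. Let $x(e)=\mathbb P(e\text{ is present})$. By Proposition \ref{green}(d) we can fix $r_0$ so that $O\cup\De\subset\Omega_{r_0-1}$, and $x(e)\ge1/4$ for all edges $e$ not contained in $\Omega_{r_0}$.

For a function $h$ on the points of the triangular lattice, let $\nabla h(e)$ be its value to the left of $e$ minus its value to the right, with $e$ oriented from white to black. Regard a tiling $m$ of the complement of $O$ or of $\De$ as a $0$--$1$ function on edges. Then $m-x$ sums to zero at each vertex outside $\Omega_{r_0}$, and its flux through $\partial\Omega_{r_0}$ vanishes because $\q(O)=\q(\De)$. So $m=x+\nabla h_m$ for a function $h_m$ on $\{\|\cdot\|\ge r_0\}$, with increments at most 1 in absolute value.

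Let $m$ have law $\mathbb P$. The covariance of two disjoint edges $wb$ and $w'b'$ is at most $|P_\De(b,w')P_\De(b',w)|$ in absolute value. By Proposition \ref{green}(d) and \eqref{Pas}, the difference of $h_m$ between any two points of $\partial\Omega_r$ has variance $O(r)$, and it has mean zero. Apply Chebyshev's inequality at 100 evenly spaced points of $\partial\Omega_r$. For large even $r$ we find that, with positive probability, $|h_m|\le r/8$ on $\partial\Omega_r$ after a constant is added to $h_m$. Take such an $m$.

Let $h_O$ come from a fixed tiling of the complement of $O$, and let $|h_O|\le J$ on $\partial\Omega_{r_0}$. We may assume $r/2\ge r_0+4J$. Put $\psi_1=(J-(\|\cdot\|-r_0)/4)_+$ and $\psi_2=(\|\cdot\|-r/2)_+/4$, and define
\[
h=\begin{cases}\max(-\psi_1,\min(h_O,\psi_1)),&r_0\le\|\cdot\|\le r/2,\\ \max(-\psi_2,\min(h_m,\psi_2)),&r/2\le\|\cdot\|\le r.\end{cases}
\]
Both expressions vanish on $\partial\Omega_{r/2}$. The condition $x+\nabla h\ge0$ holds for $h_O$, $h_m$, $\pm\psi_1$ and $\pm\psi_2$, and it is preserved by maxima and minima. So it holds for $h$. Also, $h=h_O$ on $\partial\Omega_{r_0}$ and $h=h_m$ on $\partial\Omega_r$.

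Let $D$ be $\Omega_r$ without the monomers that $m$ matches across $\partial\Omega_r$. Then $x+\nabla h$, completed inside $\Omega_{r_0}$ by the fixed tiling, is a fractional perfect matching of $D\setminus O$. As the graph is bipartite, $D\setminus O$ has a tiling. Only finitely many regions $D$ can arise, so $\mathbb P(E_D)>0$ for one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for total charge zero and large $R$]
Suppose first that all the holes are triangles. Applying \eqref{erep} with $O_1=\De_1+\la$ gives
\begin{equation}\label{step}
\log(1+T_\la)=a_{q_1}(\la)+\re\bigl(m_{q_1}(\la)A_1\bigr)+O(R_1^{-2}).
\end{equation}
The numbers $a_q(\la)\in\mathbb R$ and $m_q(\la)\in\C$ do not depend on the other triangles. They are determined by \eqref{step}, since we can let $R\to\infty$ with $R_1A_1$ tending to a non-zero number of any argument. Composing two displacements shows that they are additive in $\la$.

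The correlation is invariant under $z\mapsto\z z$ and $z\mapsto\bar z$. Hence
\[
a_q(\z\la)=a_q(\la),\qquad m_q(\z\la)=\z m_q(\la),\qquad m_q(\bar\la)=\overline{m_q(\la)}.
\]
As $1+\z+\z^2=0$, we get $a_q=0$. As the translation lattice is generated by one element over $\Z[\z]$, we get $m_q(\la)=\kappa_q\la$ with $\kappa_q$ real.

Displacing all the triangles by $\la$, one after another, leaves $\omega$ unchanged. So $\sum_i\kappa_{q_i}A_i=O(R^{-2})$, and by homogeneity
\[
\sum_{i<j}\frac{\kappa_{q_i}q_j-\kappa_{q_j}q_i}{z_i-z_j}=0
\]
identically. Taking the charges $q$, $1$ and $-q-1$ gives $\kappa_q=\kappa_1q$. Summing \eqref{step} along a vertical line now gives $\log\omega_2(r)=-2\kappa_1\log r+O(1)$. By Proposition \ref{pair}, $\kappa_1=1$. This proves \eqref{emain} for triangles.

For general holes we may assume that all are admissible, so that all $\rho_i>0$. The constants in \eqref{erep} do not depend on the other holes. Hence \eqref{emain} holds for the collection $\De_1,O_2,\dots,O_n$. Finally, the ratio \eqref{erep} changes by a factor $1+O(R_1^{-2})$ when $O_1$ and $\De_1$ are displaced together.
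\end{proof}

\section{The general case}\label{general}

\begin{proof}[Proof of Theorems \ref{coulomb} and \ref{const}]
Let the holes be admissible, with charges $q_i$ of sum zero, and set
\[
\Psi=\log\omega(O_1,\dots,O_n)-\frac12\sum_{i<j}q_iq_j\log\dee_{ij}.
\]
By the previous section, a unit step of any hole changes $\Psi$ by $O(R^{-2})$.

Order the holes from lowest to highest, and move the $j$th one up by $jt$ steps, for $t=1,2,\dots$. At time $t$ all distances are at least $\sqrt{R^2+t^2}$. So $\Psi$ tends to a limit, which is within $O(1/R)$ of its initial value.

This limit does not depend on the initial placement. Indeed, at time $t$ two such motions are within $O(1)$ of the dilations by $t$ of two configurations of distinct points. Join these configurations by a smooth path of configurations of distinct points. Its dilation by $t$ can be followed in $O(t)$ lattice steps, each changing $\Psi$ by $O(t^{-2})$.

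Replacing the holes by triangles one at a time, using \eqref{erep}, we conclude that
\begin{equation}\label{weak}
\omega(O_1,\dots,O_n)=\bigl(1+O(R^{-1})\bigr)\,C(q_1,\dots,q_n)\prod_i\rho(O_i)\prod_{i<j}\dee_{ij}^{\,q_iq_j/2}.
\end{equation}
In particular $\rho(O)$ does not depend on the attached triangle. The function $C$ is positive and symmetric. It is unchanged by adjoining a zero or negating all charges, and $C(0)=1$. If we set $\rho(O)=0$ for non-admissible $O$, then \eqref{weak} holds for all holes.

We next factor $C$. Let $O$ be the union of two triangles of charges $a$ and $b$ at a large distance $r$. Add distant triangles, with list of charges $\mathbf q$, to make the system neutral. Apply \eqref{weak} with $O$ regarded first as one hole and then as two. By the uniformity in \eqref{weak},
\[
\rho(O)\,C(a+b,\mathbf q)=\bigl(1+O(r^{-1})\bigr)\,C(a,b,\mathbf q)\,r^{ab/2}.
\]
Letting $r\to\infty$, we see that $\gamma(a,b)=C(a,b,\mathbf q)/C(a+b,\mathbf q)$ does not depend on $\mathbf q$. Therefore
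\[
\gamma(a,b)\gamma(a+b,1)=\gamma(b,1)\gamma(a,b+1),\qquad\gamma(a,0)=\gamma(0,a)=1.
\]
Define $c_a$ for $a\in\Z$ by $c_0=1$, $c_1=\gamma(-1,1)^{1/2}$ and $c_{a+1}=c_ac_1/\gamma(a,1)$. Induction on $|b|$ gives $\gamma(a,b)=c_ac_b/c_{a+b}$, and so $C(q_1,\dots,q_n)=\prod c_{q_i}$. We have $c_{-1}=c_1$. Then $C(a,-1,\dots,-1)=C(-a,1,\dots,1)$ shows that $c_{-a}=c_a$.

For any hole $H$ put $c(H)=c_{\q(H)}\rho(H)$. If $\De'$ is a triangle of charge $-\q(H)$ at distance $r$ from $H$, then \eqref{weak} gives
\begin{equation}\label{far}
r^{\q(H)^2/2}\,\omega(H,\De')\to c_{\q(H)}\,c(H),\qquad r\to\infty.
\end{equation}
So $c$ is invariant under reflection in a vertical lattice line, and $c(H)=\omega(H)$ for neutral $H$.

Now let $O_1,\dots,O_n$ have any total charge. Adjoin $\De'$, apply \eqref{weak}, and let $r\to\infty$. By \eqref{far} we obtain \eqref{ecoulomb} with $c$ in place of $\omega$ on both sides. In particular $C_0=c_1^2$ and
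\[
r^{\q(H)/2}\,c(H\cup\triangleleft_1(r))\to c_1\,c(H).
\]
By induction on the charge, the limits \eqref{def1} exist and $\omega=c$. This proves Theorem \ref{coulomb}. It gives $\omega_k(r)\sim\omega(\triangleright_k)^2r^{-k^2/2}$, so Theorem \ref{const} follows from Proposition \ref{pair}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
If the total charge is not zero, adjoin $\De'$ as above and send it to infinity. The estimate \eqref{emain} is uniform in the position of $\De'$, so by \eqref{far} it passes to the limit.

It remains to drop the assumption that $O_2,\dots,O_n$ are far from one another. Suppose that $R_1\to\infty$ along a sequence of placements, and that $R_1^2$ times the error in \eqref{emain} tends to infinity in absolute value. Along a subsequence, each $\mathbf x_i-\mathbf x_j$ is constant or tends to infinity. Merge the holes whose relative positions are constant. This changes $\mathbf T$ by $O(R_1^{-2})$, and produces well separated holes of fixed shapes. For these \eqref{emain} has been proved, a contradiction.
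\end{proof}

\section{The asymptotics of the coupling function in the presence of triangles}\label{analysis}

In this section we prove Proposition \ref{green}. We call a function $f$ on black vertices {\it null} where $K_Hf=0$, and a function $g$ on white vertices null where $K_H^Tg=0$. The map $v\mapsto(-1,-1,-1)-v$ exchanges the colors, negates $z$ and all charges, and conjugates $\chi$. So each statement about black functions has a white counterpart.

A triangle of charge $q$ has $q^2$ monomers. Hence our functions change sign around $\De_i$ exactly when $(z-z_i)^{q_i/2}$ does. For holomorphic $F$, Taylor's formula gives
\begin{equation}\label{taylor}
K(\chi F)=\tfrac32\chi F''+O(\max|F'''|),
\end{equation}
with the maximum taken over the three edges at the vertex.

\begin{lem}\label{compact}
Let $\mathcal U\subset\C$ be open, let $a_k\in\C$, and let $L_k\to\infty$. Let $f_k$ be real black functions with $f_k=O(1)$ and $Kf_k=o(1/L_k)$, uniformly for $\xi=(z-a_k)/L_k$ in compact subsets of $\mathcal U$. Then along a subsequence $f_k=\re(\chi F(\xi))+o(1)$ locally uniformly, with $F$ holomorphic on $\mathcal U$.
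\end{lem}

\begin{proof}
Since $\chi$ takes all three values near every point, $F$ is unique, and we may work locally. Let $\eta(\xi)$ be a smooth cutoff supported in $\mathcal U$ and equal to 1 near a closed disc. Then $\eta f_k=PK(\eta f_k)$ and $K(\eta f_k)=\eta Kf_k+h_k$. Here $h_k=O(1/L_k)$ is supported on $O(L_k^2)$ vertices, at distance of order $L_k$ from the disc. By \eqref{Pas}, on the disc we have $P(\eta Kf_k)=o(1)$ and $Ph_k=\re(\chi F_k(\xi))+O(1/L_k)$, with $F_k$ holomorphic and uniformly bounded. Apply Montel's theorem.
\end{proof}

The lemma is local, so it applies to two-valued functions as well. In the next three lemmas there is one triangle $\De=\De_p$, of charge $q$, and $z$ is measured from its center. We first construct discrete powers by integrating discrete exponentials, in the manner of \cite{Ke2} and \cite[Section 7]{Dub}.

\begin{lem}\label{powers}
For each $\al\in q/2+\Z$ there is a black function $f_\al=\chi z^\al+O(|z|^{\al-1})$ which is null outside a bounded set, and null everywhere if $\al\ge q/2$. Likewise there is a white function $g_\al=\bar\chi z^\al+O(|z|^{\al-1})$ which is null outside a bounded set, and null everywhere if $\al\ge-q/2$.
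\end{lem}

\begin{proof}
Adding $(2,2,2)$ to $p$ keeps the center and lowers $q$ by 6. By this and symmetry, it suffices to construct $f_\al$ for $\al\ge q/2$. Put $v=b-p$ and
\[
X_v(s)=\prod_{k=0}^2(1-\z^ks)^{v_k},
\]
so that $X_v(s)=O(s^{q-1})$ at infinity. For $j\in\Z$ with $v_j\ge0$ (indices are read modulo 3) define
\[
f^{(j)}(b)=\frac{\chi(b)}{\Gamma(-\al)}\int_{\arg s=-2\pi j/3}s^{-\al-1}X_v(s)\,ds .
\]
The ray runs from $0$ to $\infty$. It is split at $|s|=1$, and each part is continued meromorphically in $\al$. The poles are simple and lie at integers $\al\ge0$ or $\al\le q-1$. Those with $\al\ge q/2$ are non-negative, so they are cancelled by $1/\Gamma(-\al)$.

If $v_j,v_{j+1}\ge0$, then $f^{(j)}(b)=f^{(j+1)}(b)$ by Cauchy's theorem. If all $v_k\ge0$, then $X_v$ is a polynomial and the two parts cancel, so $f^{(j)}(b)=0$. Also $f^{(j+3)}=(-1)^qf^{(j)}$. The three half-planes $v_j\ge0$ cover the complement of $\De$ in cyclic order. So the $f^{(j)}$ define a function $f_\al$ with the required change of sign around $\De$.

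A white vertex $w\notin\De$ lies in one of these half-planes together with its three neighbors, and any neighbor in $\De$ has $f^{(j)}=0$. Since $\sum_k\z^k(1-\z^ks)=0$, we get $K_\De f_\al(w)=0$.

For the asymptotics, choose $j$ with $v_j$ maximal, and put $Z=\z^{-j}z$ and $Y(r)=X_v(\z^{-j}r)$. Then $\re Z\ge|z|/2$, $v_j\ge|z|/3-O(1)$, and
\[
|Y(r)|=\Bigl(\frac{|1-r|}{\sqrt{1+r+r^2}}\Bigr)^{v_j}(1+r+r^2)^{(q-1)/2}.
\]
So for a small fixed $\varepsilon$, the range $[\varepsilon,1/\varepsilon]$ contributes an exponentially small amount. On $[0,\varepsilon]$ we have $\log Y=-Zr+O(|Z|r^2)$, and
\[
Y^{(m)}(r)=(-Z)^me^{-Zr}+O\bigl(|Z|^{m-1}e^{-c|Z|r}\bigr).
\]
Integrating by parts $m>\al$ times gives, up to exponentially small terms,
\[
\frac1{\Gamma(-\al)}\int_0^\varepsilon r^{-\al-1}Y\,dr=\frac{(-1)^m}{\Gamma(m-\al)}\int_0^\varepsilon r^{m-\al-1}Y^{(m)}dr=Z^\al+O(|Z|^{\al-1}).
\]
This yields the term $\chi z^\al$. Finally, $Y(1/r)$ equals $r^{1-q}\overline{Y(r)}$ times a constant of modulus one. So the same calculation applies to $[1/\varepsilon,\infty)$, with $\al'=q-1-\al\le\al-1$ in place of $\al$, and with the finite extra factor $\Gamma(-\al')/\Gamma(-\al)$. That range contributes $O(|z|^{\al-1})$.
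\end{proof}

For $f$ and $g$ null outside a bounded set, define
\begin{equation}\label{flux}
[g,f]=\sum_wg\,K_\De f-\sum_bf\,K_\De^Tg=\sum_{w,b}g(w)K_\De(w,b)f(b)\bigl(\eta(w)-\eta(b)\bigr).
\end{equation}
Here $\eta$ is any finitely supported function equal to 1 on a large enough disc. Suppose that $f=\re(c\chi z^\al)+o(L^\al)$ on the annulus $L\le|z|\le2L$, as $L\to\infty$. Take for $\eta$ a smooth function of $z/L$ that drops from 1 to 0 inside this annulus. In $[g_{-1-\al},f]$, the terms that carry the oscillating factor $\bar\chi^2$ sum to $o(1)$. The others contribute $-\frac{3c}{2z}\bar\partial\eta+o(L^{-2})$ at each white vertex. White vertices have density $2/(3\sqrt3)$, so
\begin{equation}\label{res}
[g_{-1-\al},f]=-\frac c{\sqrt3}\int\frac{\bar\partial\eta}{z}\,dx\,dy+o(1)=\frac{\pi c}{\sqrt3}+o(1).
\end{equation}

\begin{lem}\label{expand}
Let $f$ be real, null outside a bounded set, and $O(|z|^{\al+1/2})$, where $\al\in q/2+\Z$. Then $f=\re(c\chi z^\al)+O(|z|^{\al-1})$, with $c=\frac{\sqrt3}\pi[g_{-1-\al},f]$.
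\end{lem}

\begin{proof}
By \eqref{res}, after subtracting $\re(cf_\al)$ we may assume that $[g_{-1-\al},f]=0$. Let $m_k$ be the maximum of $|f|/|z|^\al$ over $2^k\le|z|\le2^{k+1}$; we may assume these are not all zero. As $m_k=O(2^{k/2})$, for each $J$ there is a $k=k(J)$ that maximizes $m_k2^{-3|k-J|/4}$. It satisfies $m_l\le m_k2^{3|l-k|/4}$ for all $l$.

Suppose that $k(J)$ is unbounded. Apply Lemma \ref{compact} to $f/(m_k2^{k\al})$ at scale $2^k$. We get a function $F\ne0$ such that $F/\xi^\al$ is single-valued and holomorphic on $\C\setminus\{0\}$, and is $O(|\xi|^{3/4}+|\xi|^{-3/4})$. So $F=c'\xi^\al$ with $c'\ne0$, which contradicts \eqref{res}.

Hence $k(J)$ is bounded, so $m_J=O(2^{-3J/4})$ and $f=O(|z|^{\al-1/2})$. The same argument with $\al-1$ now gives $f=\re(c''f_{\al-1})+O(|z|^{\al-3/2})$.
\end{proof}

\begin{lem}\label{liouville}
If $f$ is null everywhere and $f=O(|z|^{q/2-1/2})$, then $f=0$.
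\end{lem}

\begin{proof}
We may take $f$ real. For $\al\le q/2-1$ the function $g_{-1-\al}$ is null everywhere, so $[g_{-1-\al},f]=0$. By repeated use of Lemma \ref{expand}, $f$ decays faster than any power.

Let the infinite cut, if there is one, run upward along a vertical lattice line. For $|t|=1$ put
\[
\varphi_x(t)=\sum_yf(x,y,-1-x-y)\,t^{-y}.
\]
These functions are smooth and uniformly bounded, and $\varphi_{x+1}=-(1+t)\varphi_x$ for large $|x|$. So for large $m$, the function $v=\varphi_m$ vanishes where $|1+t|>1$, and $u=(1+t)^{2m}\varphi_{-m}$ vanishes where $|1+t|<1$. Thus $uv=0$, and both $u$ and $v$ vanish to infinite order at $t=\z$.

Now use $K_\De f=0$ between the columns $-m$ and $m$, far below and far above the hole. It shows that the coefficient of $t^{-y}$ vanishes in $u-v$ for $y\ll0$, and in $u-(-1)^qv$ for $y\gg0$. Both of these functions have square $u^2+v^2$. Hence $u^2+v^2$ is a Laurent polynomial. It vanishes to infinite order at $\z$, so it is zero, and $u=v=0$.

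Therefore $f$ is supported in a vertical strip. By rotational symmetry it has finite support. Suppose $f\ne0$. The support is disjoint from $\De$, so for some $j$ the minimum of $b_j$ over the support is less than $p_j$. Let $b$ attain it. Then $b_k\ge p_k$ for some $k\ne j$, so $w=b-e_j$ is not in $\De$. But $b$ is the only neighbor of $w$ in the support, which contradicts $K_\De f(w)=0$.
\end{proof}

We return to $H=\De_1\cup\dots\cup\De_n$, and put $\ell(z)=1+\min_i|z-z_i|$. The next proof is a blow-up argument of the kind used in gluing constructions for elliptic equations.

\begin{lem}\label{apriori}
Fix the charges. There is a constant $C$ such that, if $n=1$ or $R$ is large,
\[
\sup\frac{\ell^{1/2}|f|}{\phi}\le C\sup\frac{\ell^{3/2}|K_Hf|}{\phi}
\]
for every real black function $f$ for which the left side is finite.
\end{lem}

\begin{proof}
Otherwise there is a sequence of configurations, with $R\to\infty$ if $n>1$, and of functions $f_k$, for which the first supremum is 1 and the second tends to 0. Choose vertices, at positions $a_k$, where $\ell^{1/2}|f_k|/\phi\ge1/2$. We pass to subsequences freely.

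Suppose that $\ell(a_k)$ is bounded, say with $a_k$ near $z_1$. Translate so that $\De_1$ is fixed. Then $f_k/\phi(z_1)$ converges to a non-zero null function on the complement of $\De_1$ which is $O(|z|^{q_1/2-1/2})$. This contradicts Lemma \ref{liouville}.

Suppose that $L_k=\ell(a_k)\to\infty$. Let $\xi_i\in\C\cup\{\infty\}$ be the limit of $(z_i-a_k)/L_k$, and let $S=\{i:\xi_i\ne\infty\}$. Then $\min_{i\in S}|\xi_i|=1$. Apply Lemma \ref{compact} to $L_k^{1/2}f_k/\phi(a_k)$, away from the points $\xi_i$. The limit $F$ has $F(0)\ne0$, and
\[
F(\xi)\prod_{i\in S}(\xi-\xi_i)^{-q_i/2}=O\Bigl(\max_{i\in S}|\xi-\xi_i|^{-1/2}\Bigr).
\]
The left side is single-valued and holomorphic, has removable singularities, and vanishes at infinity. So it is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
For neutral $H$ we have $\phi\to1$ at infinity. So Lemma \ref{apriori} applies to all functions that are $O(1/|z|)$, and (a) follows.

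\smallskip
{\it One triangle.} Let $H$ consist of $\De$ and an opposite triangle that tends to infinity. By Lemma \ref{apriori}, a subsequence of $P_H(\cdot,w)$ converges to a solution $P_\De(\cdot,w)$ of $K_\De f=\delta_w$ which is $O(|z|^{q/2-1/2})$. It is unique by Lemma \ref{liouville}. By Lemma \ref{expand},
\begin{equation}\label{one}
P_\De(\cdot,w)=\re(c_w\chi z^{q/2-1})+O(|z|^{q/2-2})
\end{equation}
for some $c_w\in\C$. Define $Q_\De(b,w)=c_wf_{q/2}(b)$. For $q=0$, uniqueness and \eqref{Pas} give $P_\De=P$, $f_0=\chi$ and $c_w=\frac{\sqrt3}\pi\bar\chi(w)$.

For (d), let $w$ be at distance $r$ from the center. Let $\eta$ be a smooth cutoff which equals 1 within $r/4$ of $w$, and 0 beyond $r/2$. Then $K_\De(P_\De(\cdot,w)-\eta P(\cdot,w))$ is $O(r^{-2})$ and is supported where $\ell$ is comparable to $r$. So (d) follows from Lemma \ref{apriori} with $n=1$.

\smallskip
{\it An approximate inverse.} Put the origin at $z_1$. Write $q=q_1$, $\De=\De_1$, $L=\min_{j>1}|z_j|$ and $\psi=\phi/\phi(0)$, and fix $b$ and $w$ near $0$. Let
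\[
\Theta(z)=\prod_{j>1}(1-z/z_j)^{q_j/2}=1+A_1z+A'z^2+\Theta_3(z),\qquad F=c_wz^{q/2-1}\Theta .
\]
Here $A'=O(L^{-2})$, and $\Theta_3=O(|z|^3/L^3)$ for $|z|\le L/2$. On this disc define
\[
u_0=P_\De(\cdot,w)+\re\bigl(c_w(A_1f_{q/2}+A'f_{q/2+1}+\chi z^{q/2-1}\Theta_3)\bigr).
\]
By \eqref{taylor}, $K_Hu_0=\delta_w+O(\psi L^{-3})$ for $|z|\le L/3$. By \eqref{one} and Lemma \ref{powers}, $u_0=\re(\chi F)+O(\psi L^{-2})$ where $|z|$ is comparable to $L$.

Let $u$ equal $u_0$ for $|z|\le L/8$ and $\re(\chi F)$ for $|z|\ge L/4$, interpolating with a smooth cutoff. Then $h=K_Hu-\delta_w$ satisfies
\begin{equation}\label{h}
h=\begin{cases}O(\psi L^{-3}),&|z|\le L/2,\\[2pt]
\frac32\re(\chi F'')+O(\psi L^{-1}\ell^{-3})=O(\psi L^{-1}\ell^{-2}),&|z|>L/2.\end{cases}
\end{equation}
At vertices next to the holes, where \eqref{taylor} does not apply, these estimates follow from the bounds on $\Theta_3$ and on $F=O(\psi/|z|)$. Lemma \ref{apriori} now gives
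\begin{equation}\label{col}
P_H(\cdot,w)=u+O(\psi L^{-1}\ell^{-1/2}).
\end{equation}
The white counterpart applies to $g=P_H(b,\cdot)$, with $F^*=c_b^*z^{-q/2-1}/\Theta$ in place of $F$, for a constant $c_b^*$. It gives
\begin{equation}\label{row}
g=\begin{cases}O(\psi^{-1}\ell^{-1}),&|z|\le L/2,\\[2pt]
\re(\bar\chi F^*)+O(\psi^{-1}L^{-1}\ell^{-1/2})=O(\psi^{-1}L^{-1}),&|z|>L/2.\end{cases}
\end{equation}
Any of the triangles can play the role of $\De_1$, so \eqref{col} and \eqref{row} prove (c).

\smallskip
{\it The error near the hole.} We have $u(b)=P_\De(b,w)+\re(A_1Q_\De(b,w))+O(L^{-2})$. Both $g$ and $u-P_H(\cdot,w)$ are $O(1/|z|)$ at infinity, so summation by parts as in \eqref{flux} gives
\[
u(b)-P_H(b,w)=\sum gh .
\]
To prove (b) we must show that this sum is $O(L^{-2})$. By \eqref{h} and \eqref{row}, the disc $|z|\le L/2$ contributes $O(L^{-2})$. Since $\sum\ell^{-5/2}=O(1)$, the rest is
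\[
\tfrac34\re\sum_{|z|>L/2}\bigl(F^*F''+\chi^2\overline{F^*}F''\bigr)+O(L^{-2}).
\]

For the terms with $\chi^2$, group the white vertices in triples of nearby vertices on which $\chi$ takes all three values. Each complete triple contributes $O(L^{-2}\ell^{-3})$. There are $O(L)$ incomplete triples along $|z|=L/2$, contributing $O(L^{-4})$ each, and $O(1)$ at the holes, contributing $O(L^{-2})$ each. The total is $O(L^{-2})$.

The function $F^*F''$ is a linear combination, with fixed coefficients, of the functions
\[
\frac1{z^2(z-z_i)(z-z_j)},\qquad1\le i,j\le n.
\]
Fix $i$ and $j$, and let $\sigma=|z_i-z_j|$. By the inequality of arithmetic and geometric means, the vertices with $|z-z_i|,|z-z_j|\ge L/8$ contribute $O(L^{-2})$, even in absolute value. If $\sigma\ge L/4$, the remaining vertices contribute $O(L^{-3}\cdot L)$.

If $\sigma<L/4$, we may assume $i\ne1$, and it suffices to sum over $|z-z_i|<L/2$. The part $|z-z_i|\le2\sigma$ contributes $O(L^{-2})$. On the remaining annulus the summand is
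\[
\frac1{z_i^2(z-z_i)^2}+O\Bigl(\frac{\sigma}{L^2|z-z_i|^3}+\frac1{L^3|z-z_i|}\Bigr).
\]
The error term sums to $O(L^{-2})$. The first term sums to zero over all white vertices of the annulus, because rotation by $120^\circ$ about $z_i$ permutes them. Omitting the boundedly many vertices of $H$ changes this sum by $O(L^{-2})$. This proves (b).
\end{proof}

\section{Average first step and average lozenge orientation}

Let $\mathbf v=\frac16\sum(1+T_\la)\la$, summed over the six unit lattice vectors, be the average first step of $O_1$ considered in \cite[Section 8]{micro}. The following result extends \cite[Theorem 8.1]{micro} and \cite[Theorem 1.1]{ef} to arbitrary holes.

\begin{theo}\label{field}
Under the assumptions of Theorem \ref{main}, $\mathbf v=\frac12\q(O_1)\mathbf T+O(R_1^{-2})$. If $O_1$ is a lozenge, and $\mathbf n$ is the unit vector from its left-pointing to its right-pointing monomer, then its probability in the presence of the other holes is
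\[
\frac{\omega(O_1,O_2,\dots,O_n)}{\omega(O_2,\dots,O_n)}=\frac13+\frac1\pi\,\mathbf T\cdot\mathbf n+O(R_1^{-2}).
\]
Hence the field of average lozenge orientations is $\mathbf F=\frac3{2\pi}\mathbf T+O(R_1^{-2})$.
\end{theo}

\begin{proof}
The first statement follows from \eqref{emain} and $\sum(\mathbf T\cdot\la)\la=3\mathbf T$. For the second, let $O_1=\{w,w+e_j\}$ and use \eqref{erep} with $\De_1$ empty. When the other holes are triangles, Propositions \ref{det}(b) and \ref{green}(b) show that the ratio is
\[
|P_H(w+e_j,w)|=\frac13+\frac{\sqrt3}\pi\re(\z^jA_1)+O(R_1^{-2}).
\]
This identifies $\rho_1$ and $\mu_1$, and $\sqrt3\re(\z^jA_1)=\mathbf T\cdot\mathbf n$. Neutrality and separation are removed as in Section \ref{general}. Summing over the three lozenges that can cover $w$ gives $\mathbf F$.
\end{proof}

All our results concern the bulk. The conjectures of \cite[Section 9]{micro} for regions with boundary are not addressed here.

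\begin{thebibliography}{99}

\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, {\it Ann. of Math.} {\bf 181} (2015).

\bibitem{CR} D. Cimasoni and N. Reshetikhin, Dimers on surface graphs and spin structures I, {\it Comm. Math. Phys.} {\bf 275} (2007).

\bibitem{sc} M. Ciucu, A random tiling model for two dimensional electrostatics, {\it Mem. Amer. Math. Soc.} {\bf 178} (2005).

\bibitem{ov} M. Ciucu, Dimer packings with gaps and electrostatics, {\it Proc. Natl. Acad. Sci. USA} {\bf 105} (2008).

\bibitem{ec} M. Ciucu, The scaling limit of the correlation of holes on the triangular lattice with periodic boundary conditions, {\it Mem. Amer. Math. Soc.} {\bf 199} (2009).

\bibitem{ef} M. Ciucu, The emergence of the electrostatic field as a Feynman sum in random tilings with holes, {\it Trans. Amer. Math. Soc.} {\bf 362} (2010).

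\bibitem{gd} M. Ciucu, The interaction of collinear gaps of arbitrary charge in a two dimensional dimer system, {\it Comm. Math. Phys.} {\bf 330} (2014).

\bibitem{gsp} M. Ciucu, Gaps in dimer systems on doubly periodic planar bipartite graphs, {\it Proc. Amer. Math. Soc.} {\bf 145} (2017).

\bibitem{micro} M. Ciucu, The effect of microscopic gap displacement on the correlation of gaps in dimer systems, arXiv:2012.03770.

\bibitem{CF} M. Ciucu and I. Fischer, Lozenge tilings of hexagons with removed core and satellites, arXiv:1910.11004.

\bibitem{DIK} P. Deift, A. Its and I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher--Hartwig singularities, {\it Ann. of Math.} {\bf 174} (2011).

\bibitem{Dub} J. Dub\'edat, Dimers and families of Cauchy--Riemann operators I, {\it J. Amer. Math. Soc.} {\bf 28} (2015).

\bibitem{Ehr} T. Ehrhardt, A status report on the asymptotic behavior of Toeplitz determinants with Fisher--Hartwig singularities, {\it Oper. Theory Adv. Appl.} {\bf 124} (2001).

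\bibitem{FS} M. E. Fisher and J. Stephenson, Statistical mechanics of dimers on a plane lattice II. Dimer correlations and monomers, {\it Phys. Rev.} {\bf 132} (1963).

\bibitem{Har} R. E. Hartwig, Monomer pair correlations, {\it J. Math. Phys.} {\bf 7} (1966).

\bibitem{Ke} R. Kenyon, Local statistics of lattice dimers, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 33} (1997).

\bibitem{Ke2} R. Kenyon, The Laplacian and Dirac operators on critical planar graphs, {\it Invent. Math.} {\bf 150} (2002).

\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, {\it Ann. of Math.} {\bf 163} (2006).

\bibitem{Th} W. P. Thurston, Conway's tiling groups, {\it Amer. Math. Monthly} {\bf 97} (1990).

\end{thebibliography}

\end{document}
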